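# The exact threshold for average-case matrix discrepancy, and a Parisi formula for general convex constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W_1,\dots,W_n$ be independent $d\times d$ GOE matrices with $n/d^2\to\tau$. For every $\tau>0$ we prove that $n^{-1/2}\min_{x\in\{\pm1\}^n}\|\sum_i x_iW_i\|_{\rm op}$ converges in probability. We give variational formulas for the limit and for the exponential growth rate of the number of solutions. The first-moment threshold is exact for small margins, where solutions are frozen, and is strictly too low at intermediate margins. These results follow from a Parisi formula for the Ising perceptron with a general convex potential, which requires no product structure or symmetry.

## 1. Introduction

### 1.1 The problem and previous work

A GOE matrix is symmetric, with independent entries $W_{ab}\sim N(0,(1+\delta_{ab})/d)$ for $a\le b$. Let $d\to\infty$ with $n/d^2\to\tau\in(0,\infty)$, and put
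$$Z_\kappa=\#\Big\{x\in\{\pm1\}^n:\Big\|\sum_i x_iW_i\Big\|_{\rm op}\le\kappa\sqrt n\Big\}.$$
A fixed signing has margin $2+o(1)$, so the interesting range is $\kappa<2$. We write whp for "with probability tending to one".

Kunisky and Zhang [KZ] introduced the problem and found the order of the discrepancy. The regime $n\gg d^2\log n$ is treated in [KOWZ]. Maillard [M] proved that $Z_\kappa=0$ whp below the first-moment threshold
$$\tau_1(\kappa)=\frac1{\log2}\Big(-\frac{\kappa^4}{128}+\frac{\kappa^2}8-\frac12\log\frac\kappa2-\frac38\Big),$$
and that $Z_\kappa\ge1$ whp above a larger finite value $\tau_2(\kappa)$. Under an unproved hypothesis, he showed that the second moment method fails when
$$\tau<\tau_f(\kappa):=\tfrac12(1-\kappa^2/4)^4.$$
He asked for the exact threshold, the limit of $d^{-2}\log Z_\kappa$, and whether solutions are frozen.

Chen and El Alaoui [CE] and Kızıldağ and Li [KL] have since given efficient algorithms. The former also enlarge the known satisfiable region. Stojnic [S] gave predictions based on a proxy model. To our knowledge, the threshold was not known for any $\kappa<2$, and [KL] record it as open.

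For vectors, the threshold of the symmetric binary perceptron equals its first-moment bound [APZ, PX, ALS]. The free energy of the Ising perceptron with a separable potential $\sum_a f(y_a)$ was recently determined in [O]; see also [CM]. An operator-norm constraint is not of this form.

### 1.2 Results

Throughout, $g,g_1,g_2,\dots$ are independent standard Gaussian vectors. Let $\zeta\ge0$ be a step function on $[0,T]$ with values $\zeta_1,\dots,\zeta_k$ on consecutive intervals of lengths $v_1,\dots,v_k$. For Lipschitz $f:\mathbb R^N\to\mathbb R$, define
$$f_k=f,\qquad f_{j-1}(y)=\zeta_j^{-1}\log\mathbb E\,e^{\zeta_jf_j(y+\sqrt{v_j}\,g)},\qquad \mathcal P_\zeta(f)=f_0(0).$$
When $\zeta_j=0$, the step is an ordinary expectation.

A *path* is a nondecreasing right-continuous step function $p:[0,1)\to[0,\infty)$. Write $\zeta_p(t)={\rm Leb}\{s:p(s)\le t\}$, and let $\mathcal Q$ be the set of paths with values in $[0,1)$. For a path $c$ and $p\in\mathcal Q$, set
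$$I(c)=\mathcal P_{\zeta_c}(\log2\cosh)-\frac T2,\qquad S(p)=\sup_c\Big\{I(c)+\frac12\int_0^1pc\Big\}.$$
Here $\zeta_c$ is taken on $[0,T]$, and $I(c)$ does not depend on the choice of $T\ge\max c$. We will see that $\log2\le S(p)<\infty$.

Let $(\mathsf B_t)_{t\le1}$ be a free Brownian motion with normalized trace ${\rm tr}$, and write $\|U\|_q=({\rm tr}|U|^q)^{1/q}$. Let $L^2_t$ be the $\|\cdot\|_2$-closure of the self-adjoint polynomials in $(\mathsf B_s)_{s\le t}$. Let $U_t$ denote the orthogonal projection of $U$ onto $L^2_t$. Define
$$E_\kappa(p)=\sup_{U\in L_1^2}\Big\{{\rm tr}(U\mathsf B_1)-\kappa\|U\|_1-\int_0^1\zeta_p(t)\|U_t\|_2^2\,dt\Big\},$$
$$\tau_c(\kappa)=\sup_{p\in\mathcal Q}\frac{E_\kappa(p)}{S(p)},\qquad \Xi(\tau,\kappa)=\inf_{p\in\mathcal Q}\{\tau S(p)-E_\kappa(p)\}.$$

**Theorem 1 (exact threshold).** The function $\tau_c$ is a convex decreasing bijection from $(0,2)$ onto $(0,\infty)$. For every $\kappa\in(0,2)$:

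1. If $\tau<\tau_c(\kappa)$, then $Z_\kappa=0$ whp.
2. If $\tau>\tau_c(\kappa)$, then $d^{-2}\log Z_\kappa\to\Xi(\tau,\kappa)>0$ in probability.

Consequently, in probability,
$$\min_x\frac{\|\sum_ix_iW_i\|_{\rm op}}{\sqrt n}\longrightarrow\sup_{p\in\mathcal Q}\ \sup_{U\in L_1^2,\ \|U\|_1=1}\Bigg\{{\rm tr}(U\mathsf B_1)-2\sqrt{\tau S(p)\int_0^1\zeta_p(t)\|U_t\|_2^2\,dt}\Bigg\}.$$

**Theorem 2 (comparison with the first moment).**

1. There is $\kappa_0>0$ such that $\tau_c(\kappa)=\tau_1(\kappa)$ for all $\kappa\le\kappa_0$. For these $\kappa$ and all $\tau>\tau_1$, we have $\Xi=(\tau-\tau_1)\log2$. Solutions are then frozen: there is $s_0>0$ such that, for every $a\in(0,s_0)$, whp all but an exponentially small fraction of solutions have no solution at Hamming distance in $[an,s_0n]$.
2. If $\kappa<2$ and $\tau<\tau_f(\kappa)$, then $\Xi<(\tau-\tau_1)\log2$ and $\liminf d^{-2}\log\big(\mathbb EZ_\kappa^2/(\mathbb EZ_\kappa)^2\big)>0$. In particular, $\tau_c(\kappa)>\tau_1(\kappa)$ whenever $\tau_1(\kappa)<\tau_f(\kappa)$.

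The last condition holds at $\kappa=1$, and numerically for $0.718\lesssim\kappa\lesssim1.652$ [M]. We do not determine the exact set on which $\tau_c=\tau_1$.

Both theorems rest on a general result. Call a convex function $F:\mathbb R^N\to\mathbb R$ *$(n,L)$-admissible* if there is a seminorm $\|\cdot\|_*$ with
$$|F(y+z)-F(y)|\le\|z\|_*\le L\sqrt n\,|z|,\qquad \mathbb E\|g\|_*\le Ln.$$
When $N=O(n)$, this just means that $F$ is convex and $O(\sqrt n)$-Lipschitz. Write $V_F(p)=\mathcal P_{\zeta_p}(-F)$, with time interval $[0,1]$, and
$$\mathcal Z_F=\sum_{x\in\{\pm1\}^n}\exp\Big(-F\Big(n^{-1/2}\sum_ix_ig_i\Big)\Big).$$

**Theorem 3 (Parisi formula).** Fix $L$. As $n\to\infty$, uniformly over all $N$ and all $(n,L)$-admissible $F$,
$$\frac1n\mathbb E\log\mathcal Z_F=\inf_{p\in\mathcal Q}\Big\{S(p)+\frac1nV_F(p)\Big\}+o(1).$$

### 1.3 Method

The main difficulty is the lower bound in Theorem 3. The usual cavity argument adds independent constraints, and a general $F$ has none. We instead prove an upper bound that remains valid for slightly *non-monotone* Parisi parameters (Proposition 6). This lets us perturb a self-consistent parameter in both directions. The resulting estimate bounds the interpolation error by the free-energy deficit, and Gronwall's inequality finishes the proof. Ultrametricity is not used.

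We draw on Guerra's interpolation [G], Talagrand's differential-inequality strategy [T], and Mourrat's contact-point method [Mo]. The covariance estimate in Lemma 5 follows the idea of stochastic localization [E]; a related estimate appears in [H]. Lemma 4 is a quantitative version, for signed measures, of a convexity theorem of Chen, Issa and Mourrat [CIM].

## 2. Preliminaries

We use standard facts about $\mathcal P_\zeta$, all consequences of Itô's formula (see [AC]). We have $\mathcal P_\zeta(f)=\varphi(0,0)$, where
$$\partial_t\varphi+\tfrac12\big({\rm Tr}\,\nabla^2\varphi+\zeta|\nabla\varphi|^2\big)=0,\qquad\varphi(T,\cdot)=f.$$
For a Brownian motion $B$,
$$\mathcal P_\zeta(f)=\sup_{a\text{ adapted}}\mathbb E\Big[f\Big(B_T+\int\zeta a\,dt\Big)-\frac12\int\zeta|a|^2dt\Big].\tag{1}$$
For smooth $f$, the optimal control is the martingale $u_t=\nabla\varphi(t,X_t)$, where $dX=\zeta u\,dt+dB$. It satisfies $du=\nabla^2\varphi\,dB$. The first variation of $\mathcal P_\zeta(f)$ in $\zeta$ is $\frac12\int\delta\zeta\,\mathbb E|u_t|^2dt$. In particular,
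$$|V_F(p)-V_F(p')|\le\tfrac12L^2n\|p-p'\|_{L^1}.\tag{2}$$
If $f$ is concave, then
$$\mathcal P_{\zeta'}(f)\le\mathcal P_\zeta(f)+\frac12\int(\zeta'-\zeta)\,\mathbb E|u_t|^2dt.\tag{3}$$
To see this, insert $f(y)\le f(X_T)+u_T\cdot(y-X_T)$ into (1) for $\zeta'$, use the martingale property, and maximize over $a_t$ pointwise.

**The one-spin functional.** Let $\zeta\in[0,2]^K$, not necessarily monotone. Set $\zeta_{K+1}=1$ and $\mu_j=\zeta_{j+1}-\zeta_j$, with positive and negative parts $\mu_j^\pm$. Given $0=c_0\le c_1\le\dots\le c_K\le T$, let $\zeta(\cdot)$ equal $\zeta_j$ on $(c_{j-1},c_j]$ and $1$ on $(c_K,T]$. With $f=\log2\cosh$, put
$$I(\zeta,c)=\varphi(0,0)-T/2,\qquad\rho(s)=\mathbb E\,\varphi_x(s,X_s)^2.$$
The first-variation formula gives
$$\partial_{\zeta_j}I=\frac12\int_{c_{j-1}}^{c_j}\rho,\qquad\partial_{c_j}I=-\frac12\mu_j\rho(c_j).\tag{4}$$

**Lemma 4.** There are $b,\varepsilon_0,C>0$, depending only on $T$, such that:

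1. $\rho(0)=0$, $\rho<1$, and $0\le\rho'\le C$. Each $\rho(s)$ is $C$-Lipschitz as a function of $\zeta(\cdot)\in L^1$.
2. If $\sum_j\mu_j^-\le\varepsilon_0$, then for all $w\in\mathbb R^K$,
$$b\sum_j\mu_j^+w_j^2-C\sum_j\mu_j^-w_j^2\le-\nabla_c^2I[w,w]\le C\sum_j|\mu_j|w_j^2.$$

*Proof.* The function $\varphi$ is even in $x$, $|\varphi_x|<1$, and
$$\varphi_{xx}(t,x)=\mathbb E\Big[\cosh^{-2}X_T+\int_t^T\zeta\varphi_{xx}^2\,\Big|\,X_t=x\Big].$$
By Itô's isometry, the conditional expectation of $\int_t^T\varphi_{xx}^2$ is at most $1$. Hence $0\le\varphi_{xx}\le3$. Since the drift is bounded, $\varphi_{xx}$ is also bounded away from zero on $|x|\le1$. Moreover $\rho'=\mathbb E\varphi_{xx}^2$.

For $t\le s$, let $f^s(t,x)=\mathbb E[\varphi_x(s,X_s)^2\mid X_t=x]$. Its derivative $\psi=f_x^s$ is odd and solves
$$\psi_t+\tfrac12\psi_{xx}+\zeta\varphi_x\psi_x+\zeta\varphi_{xx}\psi=0,\qquad\psi(s,\cdot)=2\varphi_x\varphi_{xx}.$$
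By the maximum principle, $0\le\psi\le C$ for $x\ge0$.

On $[0,1]$, the function $\omega(x)=x(1-x^2)^2$ satisfies $\frac12\omega''+a\omega'\ge-C\omega$ for all $a\in[0,2]$. Comparison gives $\psi(t,x)\ge b_0e^{-C(s-t)}\omega(x)$ there, for some $b_0(T)>0$. Thus
$$f^s_{xx}(0,0)\ge b_0e^{-CT}.\tag{5}$$

The first variation of $\varphi(t,x)$ is $\frac12\int_t^T\delta\zeta(s)f^s(t,x)\,ds$. Varying the terminal value and the drift in $\rho(s)=f^s(0,0)$ therefore gives $\delta\rho(s)=\int k(s,s')\,\delta\zeta(s')\,ds'$. The kernel is symmetric, and for $s\le s'$ it equals
$$k(s,s')=\mathbb E(\varphi_xf_x^{s'})(s,X_s)+\frac12\mathbb E\int_0^s\zeta(t)\,(f_x^sf_x^{s'})(t,X_t)\,dt.$$
It is continuous and bounded, which completes part 1. It is nonnegative because $\varphi_x$ and $f^s_x$ have the sign of $x$.

For part 2, we may assume $0<c_1<\dots<c_K<T$ by continuity. Write $k_{ij}=k(c_i,c_j)$. Then
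$$\partial_{c_i}[\rho(c_j)]=\mathbf 1_{i=j}\,\rho'(c_j)-\mu_ik_{ij}.$$
Shifting all of $c_1,\dots,c_K$ to the right amounts to starting the diffusion earlier. Since $\varphi_x(0,0)=0$, this gives
$$b_j:=\rho'(c_j)-\sum_i\mu_ik_{ij}=\tfrac12f^{c_j}_{xx}(0,0).$$
By (4),
$$-2\nabla_c^2I[w,w]=\sum_j\mu_jb_jw_j^2+\frac12\sum_{i,j}\mu_i\mu_jk_{ij}(w_i-w_j)^2.$$
For $\varepsilon_0\le1$ we have $\sum|\mu_j|\le3$, and the upper bound follows. In the double sum, pairs of equal sign contribute nonnegatively. The other pairs contribute at least $-C\varepsilon_0\sum\mu_j^+w_j^2-C\sum\mu_j^-w_j^2$. Now use (5) and take $\varepsilon_0$ small. ∎

In particular, $I$ is concave on paths, as one sees by passing to a common partition. Let $h$ be a path with associated function $\rho$. By (4) and concavity,
$$p=\rho\circ h\quad\Longrightarrow\quad S(p)=I(h)+\frac12\int_0^1ph.\tag{6}$$
For a constant path $h$, we get the constant path $p\equiv\mathbb E\tanh^2(\sqrt h\,g)$, which takes every value in $[0,1)$. Since $S$ is monotone, $\log2=S(0)\le S(p)<\infty$ on $\mathcal Q$. Expanding at $h=0$ gives, for the constant path $q$,
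$$S(q)=\log2+q^2/4+O(q^3).\tag{7}$$

## 3. Interpolation and the upper bound

To prove Theorem 3, it suffices to consider an arbitrary sequence $F=F_n$, and we may pass to subsequences.

Replacing $F$ by $\mathbb EF(\cdot+ag)$ changes it by at most $aLn$ and preserves admissibility. The new Hessian is $a^{-1}\mathbb E[\nabla F(\cdot+ag)g^{\mathsf T}]$. By Bessel's inequality, its Hilbert–Schmidt norm is at most $L\sqrt n/a$. Since $a>0$ is arbitrary, we may assume that $F$ is smooth, that $F(0)=0$, and that $\|\nabla^2F\|_{\rm HS}=O(\sqrt n)$.

### 3.1 The interpolating system

Fix small $m,\eta>0$ and a large integer $K$. Put
$$T=L^2+2,\qquad\Delta=T/K.$$
We will let $n\to\infty$, then $K\to\infty$, then $m,\eta\to0$. In Sections 3 and 4, constants $C$ depend only on $L,m,\eta$. **They do not depend on $K$.**

Let $\zeta\in\mathcal O:=(m/2,2)^K$. Set $\zeta_0=m$, $\zeta_{K+1}=1$, and $\mu_j=\zeta_{j+1}-\zeta_j$ for $0\le j\le K$. Given $0=r_0\le\dots\le r_K\le r_{K+1}=1$, possibly depending on $n$, put
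$$v_j(t)=(1-t)(r_j-r_{j-1})+\eta\Delta\quad(1\le j\le K),\qquad v_{K+1}(t)=(1-t)(1-r_K).$$
For $t=k/n$, take independent standard Gaussian vectors $\xi_j$ and define
$$y=\frac1{\sqrt n}\sum_{i\le k}x_ig_i+\sum_{j=1}^{K+1}\sqrt{v_j(t)}\,\xi_j,\qquad Y_K=\log\sum_{x\in\{\pm1\}^k}\mathbb E_{\xi_{K+1}}e^{-F(y)}.$$
Level $0$ consists of the $g_i$, and level $j\ge1$ consists of $\xi_j$. Integrate out the levels in turn:
$$Y_{j-1}=\zeta_j^{-1}\log\mathbb E_{\text{level }j}\,e^{\zeta_jY_j}\quad(j=K,\dots,0),\qquad\Phi_n(t,\zeta)=Y_{-1}/n.$$
Extend $\Phi_n$ piecewise linearly in $t$.

If all $\mu_j\ge0$, the *path of $(\zeta,r)$* is the path $p$ equal to $r_j$ on $[\zeta_j,\zeta_{j+1})$ and to $0$ on $[0,\zeta_1)$. In this case,
$$\big|\Phi_n(0,\zeta)-\tfrac1nV_F(p)\big|+\big|\Phi_n(1,\zeta)-\tfrac1n\mathbb E\log\mathcal Z_F\big|\le C_L(m+\sqrt\eta),\tag{8}$$
where $C_L$ depends only on $L$. Indeed, the recursion is monotone, and it is additive over functions of independent variables. Removing the extra noise, of total variance $\eta T$, therefore changes $Y_{-1}$ by at most
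$$\tfrac12\log\mathbb Ee^{2\|\sqrt{\eta T}g\|_*}\le Ln\sqrt{\eta T}+L^2n\eta T.$$
Also, $\log\mathcal Z_F$ is $L\sqrt n$-Lipschitz in $(g_i)$. By Gaussian concentration, replacing $\zeta_0=m$ by $0$ costs at most $mL^2n/2$.

For $0=c_0\le\dots\le c_K\le T$, define
$$\mathcal S(\zeta,c)=I(\zeta,c)+\frac12\sum_{j=1}^K\mu_jr_jc_j.$$

**Adding one spin.** Fix such a vector $c$, and let $s\in[0,1]$. Modify the system with $k$ spins as follows:

- Use the variances $v_j((k+s)/n)$.
- Introduce a spin $\chi=\pm1$, and add $\sqrt{s/n}\,\chi g_{k+1}$ to $y$.
- Add $\sqrt{1-s}\,\chi\sum_jz_j$ to the exponent, where the independent variable $z_j\sim N(0,c_j-c_{j-1})$ belongs to level $j$.

Call the resulting value of $Y_{-1}$ $\Psi(s)$. Then
$$\Psi(0)=n\Phi_n(k/n,\zeta)+I(\zeta,c)+c_K/2,\qquad\Psi(1)=n\Phi_n((k+1)/n,\zeta).$$

Let $\mathbf P$, with expectation $\mathbf E$, be the tilted law. It samples level $j$ with conditional density $e^{\zeta_j(Y_j-Y_{j-1})}$ for $j=0,\dots,K$, and then samples the spins and $\xi_{K+1}$ from the Gibbs measure. Let $\langle\cdot\rangle_j$ be the full expectation over two copies that share levels $0,\dots,j$ and are conditionally independent afterwards. Put $u=-\nabla F(y)$ and $R=u^1\cdot u^2/n$.

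The log-density of $\mathbf P$ is the exponent minus $\sum_{j=0}^K\mu_jY_j$, up to a constant. Let $D_0=\mathbf E(|u|^2-{\rm Tr}\,\nabla^2F)/n$. Gaussian integration by parts shows that $g_{k+1}$, the $\xi_j$ and the $z_j$ contribute to $2\Psi'(s)$, respectively,
$$D_0-\sum_j\mu_j\langle\chi^1\chi^2R\rangle_j,\qquad-D_0+\sum_j\mu_jr_j\langle R\rangle_j,\qquad-c_K+\sum_j\mu_jc_j\langle\chi^1\chi^2\rangle_j.$$
No sign condition on $\mu$ is needed. Summing and integrating gives
$$n\Big[\Phi_n\big(\tfrac{k+1}n,\zeta\big)-\Phi_n\big(\tfrac kn,\zeta\big)\Big]=\mathcal S(\zeta,c)-\frac12\int_0^1\sum_{j=0}^K\mu_j\big\langle(\chi^1\chi^2-r_j)(R-c_j)\big\rangle_j\,ds.\tag{9}$$

For fixed $K$, the functions $\Phi_n$ are therefore uniformly Lipschitz in $t$. They are uniformly Lipschitz in $\zeta$ by the first-variation formula. Pass to a subsequence along which $r$ converges and $\Phi_n\to\Phi$ uniformly. Call $(t,\zeta)$ *regular* if $\Phi(t,\cdot)$ is differentiable at $\zeta$.

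**Lemma 5.**

1. For every $(t,\zeta)$ there are $0=\gamma_0\le\gamma_1\le\dots\le\gamma_K\le L^2$ such that, for all $\zeta'\in\mathcal O$,
$$\Phi(t,\zeta')\ge\Phi(t,\zeta)+\frac12\sum_{j=1}^Kv_j(t)\gamma_j\frac{\zeta_j}{\zeta'_j}(\zeta_j'-\zeta_j).\tag{10}$$
Hence any point at which a smooth function touches $\Phi(t,\cdot)$ from above is regular. At a regular point, $\partial_{\zeta_j}\Phi=v_j\gamma_j/2$.
2. At a regular point, all Dini derivatives of $\Phi$ in $t$ are within $2L^2(\sum_j\mu_j^2)^{1/2}$ of $\mathcal S(\zeta,\gamma)$.

*Proof.* Consider the modified system with fixed $c$, along any sequence with $k/n\to t$ and $s=s_n\in[0,1]$. For every parameter $\zeta'$, its value $\Psi/n$ converges to $\Phi(t,\zeta')$.

Realize the vectors $\sqrt{v_j}\,\xi_j$ as increments of a Brownian motion over consecutive intervals $J_j$ of length $v_j$. Reveal $z_j$ at the start of $J_j$. Let $\mathcal F_\theta$ be the resulting filtration, and set
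$$u_\theta=\mathbf E[u\mid\mathcal F_\theta],\qquad\Gamma_j=\frac1{nv_j}\int_{J_j}|u_\theta|^2d\theta\in[0,L^2].$$
The martingale $u_\theta$ is the gradient of the value function at time $\theta$. Itô's formula gives, for $1\le j\le K$,
$$Y_j-Y_{j-1}=\tfrac12n\zeta_jv_j\Gamma_j+O_{L^2(\mathbf P)}(\sqrt n).\tag{11}$$
The error consists of a stochastic integral of $u_\theta$ and an $O(1)$ contribution from $z_j$.

*Proof of part 1.* Let $\mathcal E$ be an event determined by levels $0,\dots,K$, with $\mathbf P(\mathcal E)$ bounded away from zero. Under $\mathbf P(\cdot\mid\mathcal E)$, the mean conditional relative entropy of level $j$ with respect to its Gaussian law is
$$\zeta_j\mathbf E[Y_j-Y_{j-1}\mid\mathcal E]+\ell_j.$$
By the chain rule, $\ell_j\ge0$ and $\sum_j\ell_j=-\log\mathbf P(\mathcal E)$. Apply the Gibbs variational inequality at each level, with parameters $\zeta'$. Since $Y_K$ does not depend on the parameters, we obtain
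$$Y_{-1}(\zeta')\ge Y_{-1}(\zeta)+\sum_{j=1}^K\Big(1-\frac{\zeta_j}{\zeta_j'}\Big)\mathbf E[Y_j-Y_{j-1}\mid\mathcal E]-O(1).$$
By (11), every limit point of $\mathbf E[\Gamma\mid\mathcal E]$ satisfies (10). Take $\mathcal E$ to be the whole space. As $|u_\theta|^2$ is a submartingale, the limit point is nondecreasing in $j$.

*Proof of part 2.* At a regular point, (10) determines $\gamma$. Applying the preceding argument to the events $\{\pm(\Gamma_j-\gamma_j)>a\}$, for $a>0$, shows that
$$\Gamma_j\to\gamma_j\quad\text{in probability}.\tag{12}$$

Let $M_\theta$ be the Hessian of the value function in the Brownian variable. Itô's isometry gives $\mathbf E\int\|M_\theta\|_{\rm HS}^2d\theta\le L^2n$. The Hessian of $\zeta^{-1}\log\mathbb Ee^{\zeta f}$ is the tilted mean of $\nabla^2f$ plus $\zeta$ times the tilted covariance of $\nabla f$. Iterating this identity, and using the law of total covariance, gives
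$$M_\theta+\mathbf E[\nabla^2F\mid\mathcal F_\theta]\succeq\frac m2\,{\rm Cov}(u\mid\mathcal F_\theta).$$
Consequently,
$$\mathbf E\int\|{\rm Cov}(u\mid\mathcal F_\theta)\|_{\rm HS}^2\,d\theta=O(n).\tag{13}$$

Let $j\le K-2$ and $\theta\in J_{j+1}$. By Jensen's inequality,
$$\langle R^2\rangle_j\le n^{-2}\,\mathbf E\big\|{\rm Cov}(u\mid\mathcal F_\theta)+u_\theta u_\theta^{\mathsf T}\big\|_{\rm HS}^2.$$
The submartingale property gives $|u_\theta|^2/n\le\mathbf E[\Gamma_{j+2}\mid\mathcal F_\theta]$. Averaging over $\theta$ and using (12) and (13), we get $\langle R^2\rangle_j\le\gamma_{j+2}^2+o(1)$. This also holds for $j=K-1,K$ if we set $\gamma_{K+1}=\gamma_{K+2}=L^2$.

The submartingale property also gives $\langle R\rangle_j\ge\gamma_j-o(1)$. Therefore
$$\langle(R-\gamma_j)^2\rangle_j\le\gamma_{j+2}^2-\gamma_j^2+o(1).$$
The right sides sum to at most $2L^4+o(1)$. Take $c=\gamma$ in (9) and apply Cauchy–Schwarz. Since the sequences $k/n\to t$ and $s_n$ were arbitrary, part 2 follows. ∎

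By the theorems of Rademacher and Fubini, almost every $\zeta$ is such that $(t,\zeta)$ is regular for almost every $t$. Call such a $\zeta$ *typical*.

### 3.2 The upper bound in Theorem 3

Let $p=p_n\in\mathcal Q$ be arbitrary. Choose $\zeta_j=m+(1-m)j/(K+1)$ and $r_j=p(\zeta_j)$ for $1\le j\le K$. The path $p'$ of $(\zeta,r)$ satisfies $p'\le p$ and $\|p-p'\|_{L^1}\le m+2/K$. For every $c$, we have $\mathcal S(\zeta,c)\le S(p')\le S(p)$.

Integrate Lemma 5(2) at typical points tending to $\zeta$. This gives
$$\Phi_n(1,\zeta)-\Phi_n(0,\zeta)\le S(p)+2L^2K^{-1/2}+o(1).$$
Together with (2) and (8), this proves the upper bound.

## 4. The lower bound in Theorem 3

### 4.1 A self-consistent parameter

Fix $n$, and consider the polytope
$$\mathcal M=\Big\{(\mu_0,\dots,\mu_K)\in[0,\Delta]^{K+1}:\sum_j\mu_j=1-m\Big\}.$$
Each $\mu\in\mathcal M$ determines a nondecreasing $\zeta$. Define successively
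$$h_0=0,\qquad h_j-h_{j-1}=\Delta-\mu_j,\qquad r_j=\rho(h_j),$$
$$A_j=\frac{2\,\partial_{\zeta_j}\Phi_n(0,\zeta)}{v_j(0)},\qquad O_j=\sum_{i=1}^jv_i(0)(h_i-A_i).$$
Here $\rho$ is associated with $(\zeta,h)$, and the derivative is taken with $r$ fixed. By Section 2,
$$0\le A_1\le\dots\le A_K\le L^2<h_K\le T,\qquad\eta\Delta\le v_j(t)\le C\Delta,\qquad|O_j-O_{j-1}|\le C\Delta.$$

The map $\mu\mapsto{\rm Proj}_{\mathcal M}(\mu-O(\mu))$ is continuous. By Brouwer's theorem it has a fixed point $\mu^*$, with parameter $\zeta^*$. From now on, $h,r,A,O$ refer to this point. It minimizes the linear function $\sum_jO_j\mu_j$ on $\mathcal M$. Hence there is $\lambda$ such that
$$O_j<\lambda\Rightarrow\mu_j^*=\Delta,\qquad O_j>\lambda\Rightarrow\mu_j^*=0.$$

We claim that $\min_jO_j\ge\lambda-C\Delta$. Consider a maximal run of indices with $O_j<\lambda$. On this run $h$ is constant and $A$ is nondecreasing. So $O$ first rises and then falls, and its minimum is at an endpoint. If the run contains $0$, then $h=0$ there, $O$ is nonincreasing, and the run does not contain $K$. If it contains $K$, then $h>L^2$ there and $O$ is increasing. In every case the minimum is attained next to an index outside the run, which proves the claim.

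Put $o_j=O_j-\min_iO_i$. We have shown that
$$o_j\ge0,\qquad o_j-o_{j-1}=v_j(0)(h_j-A_j),\qquad\mu_j^*>0\Rightarrow o_j\le C\Delta.\tag{14}$$
By (6), the path $p_n\in\mathcal Q$ of $(\zeta^*,r)$ satisfies $S(p_n)=\mathcal S(\zeta^*,h)$.

Pass to a subsequence along which all these data and $\Phi_n$ converge. Put
$$\mathcal S^*=\mathcal S(\zeta^*,h),\qquad\Phi^*(t)=\Phi(0,\zeta^*)+t\mathcal S^*.$$
By (8), it remains to prove
$$\Phi(1,\zeta^*)\ge\Phi^*(1)-C\Delta^{1/4}.\tag{15}$$

### 4.2 An upper bound for non-monotone parameters

Fix $\varepsilon>0$ with $2\varepsilon T\le\min(\varepsilon_0,m/4)$, and let
$$\mathcal D=\{\zeta:\mu_j\ge-\varepsilon\Delta\text{ for }0\le j\le K\}.$$
This is a compact subset of $\mathcal O$. On it, $\sum|\mu_j|\le2$ and Lemma 4(2) applies.

Write $\delta=\zeta-\zeta^*$, so that $\delta_0=\delta_{K+1}=0$, and let $\|\delta\|^2=\Delta\sum_j\delta_j^2$. With $\Lambda(t)=\varepsilon^{-1}e^{C_*t}$, define
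$$\Theta(t,\zeta)=\Phi^*(t)+\frac12\sum_{j=1}^Kv_j(t)\big(h_j\delta_j+\Lambda(t)\delta_j^2\big)+\frac12\sum_{j=0}^Ko_j\mu_j^+.$$

**Proposition 6.** If $C_*=C_*(L,m,\eta)$ is large enough, then $\Phi\le\Theta+C\Delta^{1/4}$ on $[0,1]\times\mathcal D$.

*Proof.* **Step 1: time zero.** By (14) and summation by parts,
$$\sum_jv_j(0)(A_j-h_j)\delta_j=\sum_jo_j(\mu_j-\mu_j^*)\le\sum_jo_j\mu_j^+.$$
Since $-F$ is concave, (3) gives $\Phi(0,\zeta)\le\Phi(0,\zeta^*)+\frac12\sum_jv_j(0)A_j\delta_j\le\Theta(0,\zeta)$.

**Step 2: expansion of $\mathcal S$.** Let $\zeta\in\mathcal D$, let $\gamma$ be nondecreasing with values in $[0,L^2]$, and put $w=\gamma-h$. We claim that
$$\mathcal S(\zeta,\gamma)\le\mathcal S^*-\frac12\sum_j(r_j-r_{j-1})h_j\delta_j+C\|\delta\|^2+C\sum_j\mu_j^-w_j^2+C\Delta.\tag{16}$$

By (4) and Lemma 4(1), $|\partial_{c_j}\mathcal S(\zeta,h)|\le C|\mu_j|\,\|\delta\|$. Apply Taylor's formula and Lemma 4(2). The negative quadratic term absorbs the linear terms with $\mu_j>0$, at a cost of $C\|\delta\|^2$. Thus
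$$\mathcal S(\zeta,\gamma)\le\mathcal S(\zeta,h)+C\|\delta\|^2+C\sum_j\mu_j^-w_j^2.$$
Next, (4) and summation by parts give
$$\mathcal S(\zeta,h)-\mathcal S^*=\frac12\sum_j\delta_j\Big[\int_{h_{j-1}}^{h_j}\rho-r_jh_j+r_{j-1}h_{j-1}\Big]+O(\|\delta\|^2),$$
where $\rho$ is associated with $(\zeta^*,h)$. The bracket equals $-(r_j-r_{j-1})h_j+O(\Delta^2)$. This proves (16).

**Step 3: contact points.** Let $\mathcal D_0=\{\zeta\in\mathcal D:\max_j\mu_j\le2\sqrt\Delta\}$. For small $\iota>0$, define the Lipschitz function
$$M(t)=\max_{\zeta\in\mathcal D_0,\ \zeta'\in\overline{\mathcal O}}\Big\{\Phi(t,\zeta')-\Theta(t,\zeta)-\frac{|\zeta-\zeta'|^2}{2\iota}\Big\}.$$
At a maximizer, $|\zeta-\zeta'|=O(\iota)$, so $\zeta'\in\mathcal O$. Step 1 gives $M(0)\le O(\iota)$. By Lemma 5(1), $(t,\zeta')$ is regular. Let $\gamma$ be its vector, and put
$$w=\gamma-h,\qquad e_j=w_j-2\Lambda\delta_j\quad(0\le j\le K).$$
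Note that $e_0=0$. The first-order conditions in $\zeta'$ and $\zeta$ give
$$v_j(t)e_j=\sigma_{j-1}-\sigma_j\qquad(1\le j\le K).$$
Here $\sigma_j$ is a subgradient at $\mu_j$ of the convex function equal to $o_j\mu^+$ on $[-\varepsilon\Delta,2\sqrt\Delta]$ and to $+\infty$ elsewhere. Thus $\sigma_j\ge0$ unless $\mu_j=-\varepsilon\Delta$, and $\sigma_j\le0$ if $\mu_j<0$.

Suppose that $\mu_j<0$ and $\sigma_j=\min_i\sigma_i$. Then $e_j\ge0$. This excludes $j=K$, because in that case $w_K<0$ and $\delta_K=\mu_K^*-\mu_K>0$. So $j<K$ and $e_{j+1}\le0$. Since $\gamma$ is nondecreasing and $h_{j+1}-h_j\le\Delta$,
$$0\le e_j\le e_j-e_{j+1}\le\Delta+2\Lambda(\mu_j-\mu_j^*)\le\Delta-2\Lambda|\mu_j|.$$
It follows that
$$|\mu_j|\le\frac\Delta{2\Lambda}<\varepsilon\Delta,\qquad|w_j|\le2\Lambda|\delta_j|+\Delta.\tag{17}$$

If $\min_i\sigma_i$ were negative, a minimizing index would have $\mu_j=-\varepsilon\Delta$, contradicting (17). So all $\sigma_i\ge0$. Every index with $\mu_j<0$ then has $\sigma_j=0=\min_i\sigma_i$, and hence satisfies (17). Therefore
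$$\sum_j\mu_j^-w_j^2\le4\Lambda\|\delta\|^2+C\Delta.\tag{18}$$
This bound is linear in $\Lambda$, which is what allows $\Lambda$ to stay finite up to time $1$.

Directly from the definition of $\Theta$,
$$\partial_t\Theta\ge\mathcal S^*-\frac12\sum_j(r_j-r_{j-1})h_j\delta_j+(\eta C_*/2-C)\Lambda\|\delta\|^2.$$
The constants here and in (16) and (18) do not depend on $C_*$. For large $C_*$, we conclude that $\mathcal S(\zeta,\gamma)\le\partial_t\Theta(t,\zeta)+C\Delta$.

On $\mathcal D_0$ we have $\sum_j\mu_j^2\le4\sqrt\Delta$. Use the maximizer at time $t$ as a competitor at slightly earlier times. Lemma 5(2) then gives, for almost every $t$,
$$M'(t)\le C\Delta^{1/4}+o_{\iota\to0}(1),$$
uniformly in $t$. Integrating and letting $\iota\to0$ proves the proposition on $\mathcal D_0$.

**Step 4: extension to $\mathcal D$.** Let $\ell=\lceil\Delta^{-1/2}\rceil$. Given $\zeta\in\mathcal D$, average its increments $\mu_j$ over consecutive blocks of between $\ell$ and $2\ell$ indices. The resulting $\bar\zeta$ lies in $\mathcal D_0$, and $\Delta\sum_j|\zeta_j-\bar\zeta_j|\le C\sqrt\Delta$.

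On each block, $o_j$ varies by at most $C\sqrt\Delta$, and averaging does not increase $\sum\mu_j^+$. Hence $\Theta(t,\bar\zeta)\le\Theta(t,\zeta)+C\sqrt\Delta$. Since $|\partial_{\zeta_j}\Phi|\le C\Delta$, we also have $\Phi(t,\zeta)\le\Phi(t,\bar\zeta)+C\sqrt\Delta$. ∎

### 4.3 The differential inequality

Choose a typical $\tilde\zeta$ so close to $\zeta^*$ that replacing one by the other costs at most $\Delta$ in each estimate below. Put
$$D(t)=\Phi^*(t)-\Phi(t,\tilde\zeta).$$
At a regular point $(t,\tilde\zeta)$, let $w=\gamma-h$. We have $\nabla_c\mathcal S(\zeta^*,h)=0$ and $0\le\mu_j^*\le\Delta$. Lemmas 4(2) and 5(2) therefore give, for almost every $t$,
$$D'(t)\le C\sum_j\mu_j^*w_j^2+C\Delta^{1/4}.\tag{19}$$

We bound this sum by testing Proposition 6 in a suitable direction. Note that $w_0=0$, $w_K<0$, and $w_{j+1}-w_j\ge-\Delta$. Let $\mathcal J=\{j:\mu_j^*>0\}$. For $0\le j\le K$, define
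$$P_j=\max_{i\in\mathcal J,\ i\le j}\big(w_i-(j-i)\Delta\big)^+,\qquad Q_j=\max_{i\in\mathcal J,\ i\ge j}\big(-w_i-(i-j)\Delta\big)^+,$$
where an empty maximum is zero. Then $P_j\le w_j^+$ and $Q_j\le w_j^-$, with equality on $\mathcal J$.

Set $\hat w=P-Q$ and $\hat w_{K+1}=0$. Since $P_0=Q_0=P_K=0$, the following hold:

- $w_j\hat w_j\ge\hat w_j^2$, and $\hat w_j=w_j$ on $\mathcal J$.
- Each increment $\hat w_{j+1}-\hat w_j$ is at least $-2\Delta$. The increments sum to zero, so their positive parts sum to at most $4T$.
- An increment is positive only if $j$ or $j+1$ lies in $\mathcal J$. In that case $o_j\le C\Delta$, by (14).

For $0<\alpha\le\varepsilon/2$, the point $\zeta=\zeta^*+\alpha\hat w$ therefore lies in $\mathcal D$ and satisfies $\sum_jo_j\mu_j^+\le C\Delta$. Bound $\Phi(t,\zeta)$ below by (10) and above by Proposition 6. This gives
$$\frac12(\alpha-C\alpha^2)\sum_jv_j(t)\hat w_j^2\le D(t)+C\Delta^{1/4}.$$
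Fix a small $\alpha$, independent of $K$. Since $\mu_j^*\le\Delta\le v_j(t)/\eta$, we obtain
$$\sum_j\mu_j^*w_j^2\le C_1D(t)+C\Delta^{1/4}$$
for a constant $C_1=C_1(L,m,\eta)$. By (19), $D'\le C_2D+C\Delta^{1/4}$ almost everywhere, with $C_2$ independent of $K$. As $D(0)\le\Delta$, Gronwall's inequality gives (15). Theorem 3 is proved. ∎

## 5. Proof of Theorem 1

For matrices, let ${\rm tr}=d^{-1}{\rm Tr}$ and $\|Y\|_q=({\rm tr}|Y|^q)^{1/q}$. Identify the symmetric matrices with $\mathbb R^N$, where $N=d(d+1)/2$, through the norm $|Y|^2=\frac{d^2}2\|Y\|_2^2$. A GOE matrix is then a standard Gaussian vector.

Let $\mathcal C_\kappa$ be the operator-norm ball of radius $\kappa$, let ${\rm dist}_2$ be the distance for $\|\cdot\|_2$, and set
$$F_\beta(Y)=\beta d^2\,{\rm dist}_2(Y,\mathcal C_\kappa).$$
This function is admissible with $L=L(\beta,\tau)$.

We use the following known facts.

- **[BG].** The GOE spectral measure satisfies a large deviation principle at speed $d^2$, with a good rate function.
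- **[M, §2].** For $\kappa\le2$, we have $-d^{-2}\log\mathbb P(W\in\mathcal C_\kappa)\to\tau_1(\kappa)\log2$. This limit is the minimum of that rate function over measures on $[-\kappa,\kappa]$.
- **[M, §2].** Conditionally on $W\in\mathcal C_\kappa$, the spectral measure satisfies a large deviation principle with rate $\frac12\int_0^\infty|\hat\nu(t)-\hat\nu_\kappa(t)|^2\,dt/t$. Here hats denote Fourier transforms, and
$$\nu_\kappa(dx)=\frac{4+\kappa^2-2x^2}{4\pi\sqrt{\kappa^2-x^2}}\,dx\ \text{ on }(-\kappa,\kappa),\qquad m_2:=\int x^2d\nu_\kappa=1-(1-\kappa^2/4)^2.$$

### 5.1 The large-$d$ limit

Define $E_{\kappa,\beta}(p)$ in the same way as $E_\kappa(p)$, with the restriction $\|U\|_2\le\beta$. Thus $E_{\kappa,\beta}\uparrow E_\kappa$ as $\beta\to\infty$. General limit theorems for convex matrix control problems appear in [GJNP]. The case we need has a short proof by duality.

**Lemma 7.** Uniformly in $p\in\mathcal Q$, we have $-d^{-2}V_{F_\beta}(p)\to E_{\kappa,\beta}(p)$.

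*Proof.* By (2) and the total boundedness of $\mathcal Q$ in $L^1$, it suffices to fix $p$. Write $\zeta=\zeta_p$. By (1), for a GOE Brownian motion $B$,
$$-d^{-2}V_{F_\beta}(p)=\inf_a\mathbb E\Big[\beta\,{\rm dist}_2\Big(B_1+\int\zeta a\,dt,\ \mathcal C_\kappa\Big)+\frac14\int\zeta\|a\|_2^2\,dt\Big].\tag{20}$$
Both for matrices and in $L_1^2$,
$$\beta\,{\rm dist}_2(X,\mathcal C_\kappa)=\sup_{\|U\|_2\le\beta}\{{\rm tr}(UX)-\kappa\|U\|_1\}.\tag{21}$$

*Upper bound.* Consider the free version of (20), with $\mathsf B$ in place of $B$ and $a_t\in L_t^2$. Insert (21) and apply the minimax theorem, using weak compactness of the ball. For fixed $U$, the optimal control is $a_t=-2U_t$. So the free problem has value $E_{\kappa,\beta}(p)$.

By continuity, this value is approached by piecewise constant controls whose values are self-adjoint polynomials in finitely many past values of $\mathsf B$. Their coefficients may be taken real, by convexity and symmetry under conjugating the coefficients. Evaluate the same polynomials at $B$. We have ${\rm dist}_2(X,\mathcal C_\kappa)^2={\rm tr}\,(|X|-\kappa)_+^2$. Asymptotic freeness of independent GOE matrices [AGZ, §5.4] now shows that the limsup of (20) is at most $E_{\kappa,\beta}(p)$.

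*Lower bound.* Let $U$ be a real self-adjoint polynomial with $\|U\|_2<\beta$, and evaluate it at $B$. Setting $U(B)$ to zero when its norm exceeds $\beta$ changes it by $o(1)$ in mean square. By (21), the value (20) is at least
$$\mathbb E\big[{\rm tr}(U(B)B_1)-\kappa\|U(B)\|_1\big]-\int\zeta(t)\,\mathbb E\big\|\mathbb E[U(B)\mid\mathcal F_t]\big\|_2^2\,dt-o(1).$$
The last expectation equals $\mathbb E\,{\rm tr}(U(B)U(B'))$, where $B'$ agrees with $B$ up to time $t$ and has independent increments afterwards. It converges to ${\rm tr}(U(\mathsf B)U(\mathsf B'))$, where the two futures are free. This equals $\|U_t\|_2^2$, because $\mathsf B$ and $\mathsf B'$ are free with amalgamation over their common past. Dominated convergence and the density of polynomials finish the proof. ∎

By Theorem 3, Lemma 7 and Gaussian concentration,
$$d^{-2}\log\mathcal Z_{F_\beta}\to\Xi_\beta:=\inf_p\{\tau S(p)-E_{\kappa,\beta}(p)\}.\tag{22}$$
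Any fixed deviation has probability $e^{-\Omega(d^2)}$. Infima commute, so $\Xi_\beta\downarrow\Xi$ as $\beta\to\infty$.

We also need the identity
$$E_\kappa(0)=\tau_1(\kappa)\log2\qquad(\kappa\le2).\tag{23}$$
To prove it, note that $V_{F_\beta}(0)=\log\mathbb Ee^{-F_\beta(W)}$, and that for every $a>0$,
$$\mathbb P(W\in\mathcal C_\kappa)\le\mathbb Ee^{-F_\beta(W)}\le\mathbb P({\rm dist}_2(W,\mathcal C_\kappa)\le a)+e^{-\beta ad^2}.$$
The closed sets $\{\nu:\int(|x|-\kappa)_+^2d\nu\le a^2\}$ decrease to the set of measures on $[-\kappa,\kappa]$. Apply [BG], let $\beta\to\infty$, and then let $a\to0$, using that the rate function is good.

### 5.2 The hard constraint

If $\tau<\tau_c(\kappa)$, then $\Xi_\beta<0$ for some $\beta$. By (22), $Z_\kappa\le\mathcal Z_{F_\beta}<1$ whp. This proves part 1.

Maillard's satisfiability theorem now gives $\tau_c\le\tau_2<\infty$ on $(0,2)$. By (23), $\tau_c\ge\tau_1>0$ there, and $\tau_1\to\infty$ as $\kappa\to0$. Since $\|\mathsf B_1\|_{\rm op}=2$, we have $\tau_c=0$ on $[2,\infty)$. Finally, $\tau_c$ is a supremum of nonincreasing affine functions of $\kappa$. It is therefore a continuous, convex, decreasing bijection from $(0,2)$ onto $(0,\infty)$.

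On the open convex set $\{\tau>\tau_c(\kappa)\}$, the function $\Xi$ is concave and satisfies $(\tau-\tau_c)\log2\le\Xi\le\tau\log2$. So it is positive and continuous there. The upper bound in part 2 follows from $Z_\kappa\le\mathcal Z_{F_\beta}$.

For the lower bound, we reserve a small fraction of the signs to repair approximate solutions. Choose $\epsilon>0$ so small that $\tau'=(1-\epsilon)\tau$ and $\kappa'=\kappa-3\sqrt\epsilon$ satisfy $\tau'>\tau_c(\kappa')$. Apply (22) with margin $\kappa'$ to the first $n'=\lfloor(1-\epsilon)n\rfloor$ matrices.

Signings at distance more than $\tau/\beta$ from $\mathcal C_{\kappa'}$ contribute at most $2^ne^{-\tau d^2}=o(1)$ to the partition function. Hence whp at least $\exp(d^2(\Xi(\tau',\kappa')-o(1)))$ partial signings satisfy
$$n^{-1/2}\sum_{i\le n'}x_iW_i=X+X',\qquad\|X\|_{\rm op}\le\kappa',\quad\|X'\|_2\le\tau/\beta.$$

Condition on the first $n'$ matrices and fix one such signing. Write $X'=|X'|e$ with $|e|=1$, so that $\|e\|_{\rm op}\le\sqrt{2/d}$. For $i>n'$, decompose $W_i=a_ie+W_i^\perp$. The $a_i$ are independent standard Gaussians, independent of the $W_i^\perp$.

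For large $\beta$, whp $\sqrt n\,|X'|\le\epsilon n/2\le\sum_{i>n'}|a_i|$. Start from $\sqrt n\,|X'|$ and choose each sign to move the running sum towards zero. This gives
$$\Big|\sqrt n\,|X'|+\sum_{i>n'}x_ia_i\Big|\le\max_i|a_i|.$$
These signs are independent of the $W_i^\perp$. Therefore $\|n^{-1/2}\sum_{i>n'}x_iW_i^\perp\|_{\rm op}\le2\sqrt\epsilon+o(1)$ whp, and the completed signing has margin at most $\kappa$.

The failure probability tends to zero uniformly over the partial signings. By Markov's inequality, whp at least half of them extend to solutions. Letting $\epsilon\to0$ proves part 2.

The normalized discrepancy thus converges to $\tau_c^{-1}(\tau)$. Now $\kappa<\tau_c^{-1}(\tau)$ if and only if $E_\kappa(p)>\tau S(p)$ for some $p$. Optimizing over the scale of $U$ gives
$$E_\kappa(p)=\sup_{\|U\|_1=1}\frac{({\rm tr}(U\mathsf B_1)-\kappa)_+^2}{4\int\zeta_p\|U_t\|_2^2\,dt}.$$
Solving for $\kappa$ yields the last formula of Theorem 1. ∎

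## 6. Proof of Theorem 2

By (23), we always have $\Xi\le(\tau-\tau_1)\log2$. Moreover,
$$\mathbb EZ_\kappa^2\le e^{o(d^2)}(\mathbb EZ_\kappa)^2\text{ along a subsequence}\quad\Longrightarrow\quad\Xi=(\tau-\tau_1)\log2.\tag{24}$$
Indeed, the Paley–Zygmund inequality then gives $\mathcal Z_{F_\beta}\ge Z_\kappa\ge\frac12\mathbb EZ_\kappa$ with probability $e^{-o(d^2)}$. The concentration in (22) forces $\Xi_\beta\ge(\tau-\tau_1)\log2$ for every $\beta$.

Let $\mathcal N$ be the standard Gaussian measure, $\pi_\beta\propto e^{-F_\beta}\mathcal N$, and $\pi_\infty=\mathcal N(\cdot\mid\mathcal C_\kappa)$. The measures $\pi_\beta$ and $\pi_\infty$ are centered and $1$-strongly log-concave. They therefore satisfy the Gaussian log-Sobolev and transport inequalities.

### 6.1 Intermediate margins

Let $q$ be a small constant path, let $Y\sim\pi_\beta$, and put $X=\sqrt q\,Y+\sqrt{1-q}\,g$. By reversibility of the Ornstein–Uhlenbeck kernel and the Gibbs variational inequality,
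$$V_{F_\beta}(0)-V_{F_\beta}(q)={\rm KL}(\mathcal N\,\|\,{\rm Law}(X))\ge\lambda N-\log\mathbb Ee^{\lambda|X|^2}.$$
Take $\lambda=q(1-m_2)/2$. Integrating over $g$ gives
$$\log\mathbb Ee^{\lambda|X|^2}=-\frac N2\log(1-2\lambda(1-q))+\log\mathbb Ee^{a|Y|^2},\qquad a=\frac{\lambda q}{1-2\lambda(1-q)}.$$
Herbst's argument bounds the last term by $a\,\mathbb E|Y|^2/(1-2a)$.

By (23), $\lim_{\beta\to\infty}\lim_{d\to\infty}d^{-2}{\rm KL}(\pi_\infty\|\pi_\beta)=0$. The transport inequality then gives $\mathbb E|Y|^2/N\to m_2$ in the same order of limits. Since $N/d^2\to1/2$,
$$E_\kappa(q)-E_\kappa(0)\ge\tfrac12\big(\lambda q(1-m_2)-\lambda^2\big)-O(q^3)=\tfrac14\tau_fq^2-O(q^3).$$
Together with (7), this gives
$$\Xi\le(\tau-\tau_1)\log2+\tfrac14(\tau-\tau_f)q^2+O(q^3).$$
For $\tau<\tau_f$ and small $q$, we obtain the strict inequality in part 2. The second-moment statement follows from (24). If $\tau_1<\tau_f$, then $\Xi(\tau_1,\kappa)<0$, so $\tau_c>\tau_1$.

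### 6.2 Small margins

Assume $\kappa\le1/2$. Two signings at Hamming distance $sn$ give the matrices $\sqrt{1-s}\,M\pm\sqrt s\,M'$, where $M,M'$ are independent GOE matrices. By symmetry we may take $s\le1/2$. Put
$$G(s)=d^{-2}\log\frac{\mathbb P(\text{both matrices lie in }\mathcal C_\kappa)}{\mathbb P(W\in\mathcal C_\kappa)^2}.$$

**Close pairs.** We claim that, for an absolute constant $c>0$ and locally uniformly in $s\in(0,1/2]$,
$$G(s)\le\tau_1\log2+s-cs^{2/3}+o(1).\tag{25}$$
Let $\kappa'=\kappa/\sqrt{1-s}\le1$ and $b=(s/10)^{1/3}$. If both matrices lie in $\mathcal C_\kappa$, then
$$M\in\mathcal C_{\kappa'},\qquad\pm\sqrt s\,M'\preceq\kappa-\sqrt{1-s}\,M.\tag{26}$$
By scaling the Gaussian density, $\mathbb P(M\in\mathcal C_{\kappa'})\le(1-s)^{-N/2}\,\mathbb P(W\in\mathcal C_\kappa)$. Condition on $M\in\mathcal C_{\kappa'}$, and distinguish two cases.

*Case 1: fewer than $bd/10$ eigenvalues of $M$ lie within $\kappa'b^2$ of $\kappa'$.* The measure $\nu_{\kappa'}$ gives mass at least $\frac3{4\pi}\arccos(1-b^2/2)\ge b/5$ to the points within $\kappa'b^2/2$ of $\kappa'$. Let $f$ be the trapezoid function equal to $1$ within distance $\kappa'b^2/2$ of $\kappa'$, and to $0$ beyond distance $\kappa'b^2$. The spectral measure $\nu$ of $M$ then satisfies $\int f\,d(\nu_{\kappa'}-\nu)\ge b/10$.

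By scale invariance, $\int|t|\,|\hat f(t)|^2dt$ is an absolute constant. Cauchy–Schwarz shows that the conditional rate function is at least $cb^2$ on this closed set of measures. So this case has conditional probability at most $e^{-(cb^2-o(1))d^2}$. The bound is locally uniform, because an $o(1)$ change in $\kappa'$ changes the conditional density of $M/\kappa'$ by a factor $e^{o(d^2)}$.

*Case 2: there are at least $k=\lceil bd/10\rceil$ such eigenvalues.* Compress $M'$ to $k$ corresponding eigenvectors. By (26), the compression must have norm at most $\kappa b^2/\sqrt s$. Given $M$, it is distributed as $\sqrt{k/d}$ times a $k\times k$ GOE matrix. That GOE matrix must therefore have norm at most $\kappa\sqrt{10b^3/s}\le1$. This has probability at most $e^{-ck^2}$.

The two cases prove (25).

**Distant pairs.** Let $s\ge\kappa$ and $q=1-2s$, so that $1-q^2\ge2\kappa$. Write out the joint Gaussian density relative to the product density, and drop the negative quadratic terms. For independent $Y,Y'\sim\pi_\infty$, this gives
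$$e^{d^2G(s)}\le(1-q^2)^{-N/2}\,\mathbb E\exp\frac{q\,Y\cdot Y'}{1-q^2}.$$
We have $\mathbb Ee^{v\cdot Y'}\le e^{|v|^2/2}$ and $|Y|^2\le\kappa^2d^2/2$. Hence
$$G(s)\le-\tfrac14\log(1-q^2)+q^2/16+o(1).\tag{27}$$

**The second moment.** Let $H$ be the binary entropy, and choose $s_1<1/2$ with $H(s_1)=\frac14\log2$. Note that $\tau_1\log2=\frac12\log(1/\kappa)+O(1)$. For small enough $\kappa$, we claim that uniformly in $s\in[0,1/2]$,
$$G(s)\le\tau_1\,(\log2-H(s))+o(1).$$
There are four ranges to check.

- For $s\to0$, use the trivial bound $G\le\tau_1\log2+o(1)$.
- For $0<s\le\kappa$, use (25) and $s+\tau_1H(s)\le Cs\log^2(1/s)\le cs^{2/3}$.
- For $\kappa\le s\le s_1$, (27) gives $G\le\frac14\log(1/\kappa)+1\le\frac34\tau_1\log2$.
- For $s\ge s_1$, (27) gives $G\le Cq^2+o(1)$, while $\log2-H(s)\ge q^2/2$ and $\tau_1$ is large.

Summing over Hamming distances gives $\mathbb EZ_\kappa^2\le e^{o(d^2)}(\mathbb EZ_\kappa)^2$ for every $\tau\ge\tau_1$. By (24), $\Xi=(\tau-\tau_1)\log2$ for these $\tau$. In particular $\Xi(\tau_1,\kappa)=0$, so $\tau_c=\tau_1$.

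**Freezing.** Fix $\tau>\tau_1$. Choose $s_0$ so that $\tau H(s)+s<cs^{2/3}$ on $(0,s_0]$. By (25), the expected number of pairs of solutions at distance in $[an,s_0n]$ is at most $e^{-\Omega(d^2)}\mathbb EZ_\kappa$. By Theorem 1, $Z_\kappa\ge e^{-o(d^2)}\mathbb EZ_\kappa$ whp. Markov's inequality completes the proof. ∎
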